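\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\f}{\mathbf f}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}

\title{The Size of Optimal Designs for Multivariate Polynomial Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On an interval, the $D$-optimal design for polynomial regression has as many support points as the model has parameters. We determine what replaces this fact in several variables when the degree is large. For every compact semi-algebraic design space with nonempty interior, we give a formula for the least number of support points per parameter that allows the $D$-efficiency to tend to one. This number is the average of a packing-type constant over a field of convex bodies. It equals one exactly when almost all of these bodies tile space by translations. Among convex design spaces, this happens only for intervals, parallelograms and centrally symmetric hexagons. On all the others, optimal designs need a fixed proportion of extra points, Fekete points lose a fixed proportion of the information, and no positive weight admits Gaussian cubature formulas of high degree. For balls and simplices the number grows exponentially with the dimension, and it equals $384/\pi^4$ in dimension $8$ and $12!/\pi^{12}$ in dimension $24$. We also prove that the efficiency of the best exact design converges when the number of runs is proportional to the number of parameters.
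\end{abstract}

\section{Introduction}

\subsection{Exact and approximate designs}
An experimenter chooses inputs $t_1,\dots,t_N$ in a \emph{design space} $\X\subset\R^n$ and observes
\[
z_i=\theta^\top\mathbf v_d(t_i)+\eps_i,\qquad i=1,\dots,N.
\]
Here $\mathbf v_d$ lists the $s=s(d):=\binom{n+d}{n}$ monomials of degree at most $d$, the vector $\theta$ is unknown, and the errors are centered, uncorrelated and of equal variance. Throughout, a design space is a compact semi-algebraic set with nonempty interior.

A \emph{design} is a finitely supported probability measure $\xi$ on $\X$, and $\#\xi$ is the number of its support points. It is \emph{exact with $N$ runs} if its weights are multiples of $1/N$. Its information matrix is $M_d(\xi):=\int\mathbf v_d\mathbf v_d^\top\,d\xi$. A $D$-optimal design $\xi_d^\star$ maximizes $\det M_d$, and the \emph{efficiency} of $\xi$ is
\[
\eff_d(\xi):=\big(\det M_d(\xi)/\det M_d(\xi_d^\star)\big)^{1/s}.
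\]

De Castro, Gamboa, Henrion, Hess and Lasserre \cite{DGHHL} drop the integrality of the weights and compute $\xi_d^\star$ by the moment-sum-of-squares hierarchy. Their Theorem~1 provides an optimal design with
\begin{equation}\label{eq:range}
s(d)\le\#\xi_d^\star\le s(2d)\sim2^ns(d).
\end{equation}
On an interval the lower bound is attained, with equal weights \cite{Fejer,Guest}, so $s$ runs already give full efficiency. In several variables this can fail; see Farrell, Kiefer and Walbran \cite{FKW} and Bos \cite{Bos}. How many points are really needed, and how much is lost on returning to exact designs? We study both questions as $d\to\infty$, starting from the \emph{redundancy}
\[
\lambda^\star(\X):=\inf\Big\{\limsup_{d\to\infty}\frac{\#\xi_d}{s(d)}\ :\ \eff_d(\xi_d)\to1\Big\}\in[1,2^n].
\]

\subsection{Contribution}
Bernstein's inequality attaches a symmetric convex body $\Omega_x$ to each interior point $x$ of $\X$. Theorem~\ref{th:main} states that
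\[
\lambda^\star(\X)=n!\int\tau(\Omega_x)\operatorname{vol}(\Omega_x)\,dx,
\]
where $1/\tau(\Omega)$ lies between the lattice packing density of $\Omega$ and its Cohn--Elkies bound, and equals one if and only if $\Omega$ tiles $\R^n$ by translations. Theorem~\ref{th:exact} shows that the best efficiency of an exact design with $N\sim\lambda s$ runs has a limit, which is less than one when $\lambda<\lambda^\star(\X)$.

Theorem~\ref{th:convex} settles the convex case: \emph{a convex design space has redundancy one if and only if it is an interval, a parallelogram or a centrally symmetric hexagon.} On every other convex design space, the lower bound in \eqref{eq:range} is missed by a constant factor in high degree. On these spaces we also obtain negative answers, in high degree, to Fej\'er's interpolation problem and to the existence of Gaussian cubature formulas. In dimensions $8$ and $24$, the solution of the sphere packing problem gives the exact redundancy of balls and simplices.

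Optimal designs and Fekete points are known to converge to the equilibrium measure \cite{BBLW,BBW}. Those results concern $\log\det M_d$ up to $o(ds)$, whereas efficiency requires an error $o(s)$. We reach this precision by splitting the model into independent trigonometric regressions, uniformly over all designs (Theorem~\ref{th:red}).

The principle that polynomials behave locally like band-limited functions is not new. It is behind density theorems of Landau type \cite{Marzo,BOC}. Together with its bearing on sampling redundancy, it is also the subject of a recent preprint of Huang \cite{Huang}, whose results we do not use. The bodies $\Omega_x$ and the bound on their volumes are due to Baran \cite{Baran}, following Bedford and Taylor \cite{BT}. Linear programming bounds for spherical designs are classical; see Yudin \cite{Yudin}. Weak tiling was introduced by Lev and Matolcsi \cite{LM}, and its link with equality in the linear programming bound appears in \cite{KLM2}. On the square, near-minimal cubature is provided by the Padua points \cite{Padua}.

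\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes the notation and introduces $\Omega_x$. Section~\ref{sec:red} reduces the design problem to trigonometric regression, which is studied in Section~\ref{sec:trig}. Section~\ref{sec:size} treats general design spaces and Section~\ref{sec:convex} treats convex ones. Examples and a conclusion follow. The appendix proves two essentially known lemmas.

\section{Polynomial optimal designs and local frequencies}\label{sec:prelim}
Let $U$ be the interior of $\X$, let $\R[x]_d$ be the polynomials of degree at most $d$, and let $\|p\|:=\max_\X|p|$. We use $|\cdot|$ for Euclidean norm, volume and cardinality. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Fourier transforms use the kernel $e^{-2\pi ik\cdot t}$. The symbol $o_\eps(1)$ denotes a quantity whose upper limit in absolute value, as $d\to\infty$, tends to zero with $\eps$. Since $\X$ is semi-algebraic, we can fix a nonzero polynomial $g$ vanishing on $\partial\X$.

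\subsection{Normalized information matrices}
Take an orthonormal basis $P_1,\dots,P_s$ of $\R[x]_d$ in $L^2(\xi_d^\star)$ and put $\f:=s^{-1/2}(P_1,\dots,P_s)^\top$. The equivalence theorem \cite{KW} says that $|\f|\le1$ on $\X$, with equality on the support of $\xi_d^\star$. For a positive measure $\nu$ on $\X$ let
\[
T(\nu):=s\int\f\f^\top d\nu .
\]
Then $T(\xi_d^\star)=I$, $\tr T(\nu)\le s\,\nu(\X)$ and $\eff_d(\xi)=\det T(\xi)^{1/s}$.

For a positive semidefinite matrix $A$ of size $m$, put $\err A:=\|A-I\|_1/m$. We shall often use the following consequence of $|a-1|=(a-1)+2(1-a)_+$. For a sequence with $\tr A\le(1+o(1))m$,
\begin{equation}\label{eq:err}
\err A\to0\iff\text{the eigenvalue distribution of $A$ tends weakly to }\delta_1 .
\end{equation}
The mean of $a-1-\log a$ over the eigenvalues $a$ of $T(\xi)$ is at most $-\log\eff_d(\xi)$. Hence $\eff_d(\xi_d)\to1$ implies $\err T(\xi_d)\to0$.

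\subsection{Adding and removing runs}
Let $D(N)$ be the maximum of $\det\sum_{i=1}^N\f(x_i)\f(x_i)^\top$ over $x_i\in\X$. The best efficiency with $N$ runs is $(s/N)D(N)^{1/s}$. We record two standard rounding estimates.

\begin{lem}\label{lem:pad}
a) Let $S\succcurlyeq0$ have eigenvalues $a_1\ge\dots\ge a_s$, and let $k\le s$. There are $x_1,\dots,x_k\in\X$ with
\[
\det\Big(S+\sum_{i=1}^k\f(x_i)\f(x_i)^\top\Big)\ge\frac{k!}{s^k}\,a_1\cdots a_{s-k}.
\]
In particular $D(s)\ge e^{-s}$.

b) For $N\ge s$ one has $D(N)\le D(N+k)\le\binom{s+k}{k}D(N)$.
\end{lem}

\begin{proof}
a) Draw the $x_i$ independently from $\xi_d^\star$. Since $\mathbb E\,\f\f^\top=I/s$, the expected determinant is $(1+\partial_t/s)^k\det(S+tI)$ at $t=0$. All terms are nonnegative, and the term of order $k$ gives the bound.

b) If $S=\sum_{i\le j}\f(x_i)\f(x_i)^\top$ is invertible, the numbers $\f(x_i)^\top S^{-1}\f(x_i)$ sum to $s$. Deleting the point with the smallest one gives $D(j-1)\ge(1-s/j)D(j)$. Multiply these inequalities.
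\end{proof}

The $s$-th roots of $k!/s^k$ and $\binom{s+k}{k}$ tend to one as $k/s\to0$.

\subsection{The Bernstein body}
\begin{defn}[Bernstein body]
For $x\in U$ let
\[
\Omega_x:=\overline{\conv}\Big\{\frac{\nabla p(x)}{2\pi k\sqrt{1-p(x)^2}}\ :\ k\ge1,\ p\in\R[x]_k,\ \|p\|<1\Big\}.
\]
Let $h_x$ be its support function, and let $\mu_\X$ be the measure $n!\,|\Omega_x|\,dx$ on $U$.
\end{defn}

The set $\Omega_x$ is symmetric. Linear polynomials show that it contains a ball independent of $x$. The Bernstein--Szeg\H o inequality on segments centered at $x$ shows that it lies in the ball of radius $1/(2\pi\dist(x,\partial\X))$. In particular,
\begin{equation}\label{eq:tangent}
\|g\,\partial_jp\|\le Ck\|p\|\qquad(p\in\R[x]_k).
\end{equation}
Countably many pairs $(p,k)$ suffice in the definition, so $x\mapsto\Omega_x$ is Borel measurable.

\begin{lem}[Baran's inequality]\label{lem:baran}
One has $\mu_\X(U)\le1$.
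\end{lem}

This follows from \cite{Baran}; a proof is given in the appendix. We shall see that equality holds.

If $x+[-\rho,\rho]^n\subset\X$, the Bernstein--Walsh inequality in each variable gives
\begin{equation}\label{eq:growth}
|p(x+z/d)|\le\|p\|\exp\Big(\sum_j|z_j|/\rho\Big)\qquad(p\in\R[x]_d,\ z\in\C^n).
\end{equation}

\begin{lem}[Local frequencies]\label{lem:local}
Let $x\in U$ with $g(x)\ne0$. Let $p_d\in\R[x]_d$, $\|p_d\|\le1$, be given for infinitely many $d$. Then a subsequence of $p_d(x+\cdot/d)$ converges locally uniformly to a function $F$ with $|F|\le1$ on $\R^n$ and $\operatorname{supp}\widehat F\subset\Omega_x$.
\end{lem}

\begin{proof}
By \eqref{eq:growth}, a subsequence converges locally uniformly on $\C^n$. Let $\mathcal F$ be the space of all such limits of $q_d(x+\cdot/d)$ along this subsequence, where $q_d$ is real, $\deg q_d\le d+O(1)$ and $\|q_d\|=O(1)$. Its elements are bounded on $\R^n$ and of exponential type. It is stable under differentiation: replace $q_d$ by $g\,\partial_jq_d/(d\,g(x))$ and use \eqref{eq:tangent}.

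We claim that
\begin{equation}\label{eq:bern}
|\partial_yF(0)|\le2\pi h_x(y)\sup_{\R^n}|F|\qquad(F\in\mathcal F,\ y\in\R^n).
\end{equation}
For odd $k$, the even polynomial $S_k(t):=\sin(k\arcsin t)/(kt)$ satisfies $S_k(0)=1$ and $|S_k(t)|\le\min(1,1/|kt|)$ on $[-1,1]$. Take $k\sim\eps d$ and let
\[
r_d(z):=q_d(z)\prod_jS_k\big((z_j-x_j)/\operatorname{diam}\X\big).
\]
Then $\nabla r_d(x)=\nabla q_d(x)$ and $\deg r_d\le(1+n\eps+o(1))d$. Separating $|z-x|\le L/d$ from $|z-x|>L/d$ and letting $L\to\infty$ gives $\limsup\|r_d\|\le\sup|F|$. The definition of $\Omega_x$, applied to $r_d$, yields \eqref{eq:bern} as $\eps\to0$.

By Bernstein's inequality for functions of exponential type, $\sum_\alpha u^\alpha\partial^\alpha F/\alpha!$ converges to $F(\cdot+u)$ uniformly on $\R^n$, together with its first derivatives. Its partial sums lie in $\mathcal F$. So \eqref{eq:bern} holds at every real point $u$, and it can be iterated. This gives $|F(u+iy)|\le e^{2\pi h_x(y)}\sup|F|$, and the Paley--Wiener--Schwartz theorem concludes.
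\end{proof}

\section{Reduction to trigonometric regression}\label{sec:red}

\subsection{Regions carrying few parameters}
Call $Z\subset\X$ \emph{$\delta$-thin} if some subspace $W\subset\R^s$ of dimension at most $\delta s$ satisfies $\dist(\f(x),W)\le\delta$ for all $x\in Z$. If $\Pi_W$ is the orthogonal projection on $W$, then
\begin{equation}\label{eq:thin}
\xi_d^\star(Z)=\int_Z|\f|^2d\xi_d^\star\le\delta^2+\int|\Pi_W\f|^2d\xi_d^\star\le\delta^2+\delta .
\end{equation}

\begin{lem}\label{lem:thin}
For every $\delta>0$ there are $t,\theta>0$ such that, for large $d$, the following sets are $\delta$-thin:

a) the set $Z_t:=\X\cap\{|g|\le t\}$;

b) every subset of $\X\setminus Z_t$ covered by at most $\theta d^n$ cubes of side $1/d$.
\end{lem}

\begin{proof}
a) Put $k=\lceil\beta d\rceil$. Let $W^\perp$ consist of the $a\in\R^s$ for which $a\cdot\f=g^kq$ with $q$ a polynomial. Then $\dim W=s(d)-s(d-k\deg g)\le\delta s$ if $\beta$ is small. Fix a cube in $\X$ on which $|g|\ge c>0$. If $|a|=1$, then $|q|\le c^{-k}$ on that cube, so $\|q\|\le C^dc^{-k}$ by the Bernstein--Walsh inequality. On $Z_t$ we get $|a\cdot\f|\le C^d(t/c)^k$, which is at most $2^{-d}$ for small $t$.

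b) The set $\X\setminus Z_t$ is at a positive distance from $\partial\X$. By \eqref{eq:growth} and Cauchy's estimates, on each cube that meets it $\f$ is within $\delta$ of a Taylor polynomial whose order depends only on $\X,t,\delta$. Let $W$ be spanned by all these Taylor coefficients, and take $\theta$ small.
\end{proof}

\subsection{The block model}
Let $\T^n=\R^n/\Z^n$. For a finite $\Lambda\subset\Z^n$ and a positive measure $\nu$ on $\T^n$, the information matrix of trigonometric regression is
\[
A_\Lambda(\nu):=\Big(\int e^{2\pi i(k-k')\cdot t}\,d\nu(t)\Big)_{k,k'\in\Lambda}.
\]
Fix symmetric convex bodies $\Omega_1,\dots,\Omega_J$, a margin $\eta>0$ and an integer $R$. A \emph{block model} is a family of disjoint cubes $Q=x_Q+(R/d)[0,1)^n\subset U$, each with a type $j\le J$. The \emph{core} of $Q$ is $x_Q+(R/d)[\eta,1-\eta]^n$. For $Q$ of type $j$ put
\[
\Lambda_Q:=R\Omega_j\cap\Z^n,\qquad m_Q:=|\Lambda_Q|,\qquad m:=\sum_Qm_Q .
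\]
Given a measure $\nu$ on $\X$, restrict $(s/m_Q)\nu$ to the core of $Q$ and transport it to $\T^n$ by $x\mapsto d(x-x_Q)/R$. Call the result $\nu_Q$, and set
\[
A(\nu):=\bigoplus_QA_{\Lambda_Q}(\nu_Q).
\]
Note that $\tr A(\nu)\le s\,\nu(\X)$.

\begin{thm}[Reduction theorem]\label{th:red}
The measure $\mu_\X$ has mass one. For every $\eps\in(0,1)$ there are $\eta<\eps$, disjoint compact sets $U_1,\dots,U_J\subset U$ of positive volume, and bodies $\Omega_j$, such that

a) $U\setminus\bigcup U_j$ has volume and $\mu_\X$-measure at most $\eps$, and $\Omega_x\subset\Omega_j\subset(1+\eps)\Omega_x$ for $x\in U_j$.

\noindent Moreover, for each large enough $R$ and then for all large $d$, there is a block model such that

b) the union of the cubes of type $j$ differs from $U_j$ by a volume that tends to zero as $d\to\infty$, and $|m-s|\le\eps s$;

c) for every positive measure $\nu$ on $\X$ of mass at most $2$, the eigenvalue distributions of $T(\nu)$ and $A(\nu)$ are within L\'evy distance $\eps$.
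\end{thm}

\begin{proof}
Let $\delta$ be small in terms of $\eps$, and take $t,\theta$ from Lemma~\ref{lem:thin}. For each $x\in U$ there is a symmetric rational polytope $K$ with $K\subset\Omega_x\subset(1+\delta)K$. By inner regularity, there are finitely many disjoint compact sets $U_j\subset U\cap\{g\ne0\}$ of positive volume, on each of which one polytope $K_j$ serves, and which leave out volume and $\mu_\X$-measure at most $\min(\eps,\theta/3)$. Put $\Omega_j:=(1+2\delta)K_j$. This gives a).

Choose $\eta<\min(\eps,1/4)$ with $4n\eta|U|\le\theta/3$. Fix a smooth function $0\le\chi\le1$, compactly supported in $(0,1)^n$ and equal to one on $[\eta,1-\eta]^n$.

\smallskip\noindent\emph{Step 1: one cube.}
Let $|F|\le1$ and $\operatorname{supp}\widehat F\subset(1+\delta)K_j$. For $k\in\Z^n\setminus R\Omega_j$, the distance $\Delta$ from $k$ to $R(1+\delta)K_j$ is at least $c\max(R,|k|)$. The function $\chi$ is within $C\Delta^{-n-1}$, in $L^1(\R^n)$, of a Schwartz function with spectrum in the ball of radius $\Delta/2$. Hence the $k$-th Fourier coefficient of $\chi(u)F(Ru)$ on $[0,1)^n$ is at most $C\Delta^{-n-1}$. The sum of these bounds over $k\notin R\Omega_j$ is at most $C/R$. Fix $R\ge1/\eta$ such that it is at most $\delta/2$ for every $j$.

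For $x\in U_j$, let $c_k(x)\in\C^s$ be the Fourier coefficients of $\chi(u)\f(x+Ru/d)$. For all large $d$, depending on $x$,
\begin{equation}\label{eq:cube}
\Big|\f(x+Ru/d)-\sum_{k\in R\Omega_j\cap\Z^n}c_k(x)e^{2\pi ik\cdot u}\Big|\le\delta\qquad(u\in[\eta,1-\eta]^n).
\end{equation}
Otherwise there are real unit vectors $a_d$ such that $p_d=a_d\cdot\f$ violates the scalar version of \eqref{eq:cube} for infinitely many $d$. The limit given by Lemma~\ref{lem:local} then contradicts the previous paragraph.

\smallskip\noindent\emph{Step 2: the grid.}
Let $U_{j,d}$ be the set of $x\in U_j$ satisfying \eqref{eq:cube}. Then $|U_{j,d}|\to|U_j|$. By averaging, some translate of the grid $(R/d)\Z^n$ has at least $(d/R)^n\sum_j|U_{j,d}|$ points in $\bigcup_jU_{j,d}$. Take these points as the corners $x_Q$, with the corresponding types. Since $U_j$ is compact, the cubes of type $j$ have volume $o(1)$ outside $U_j$. The total volume of the cubes is at least $\sum|U_j|-o(1)$, so the first part of b) follows. For large $R$ and $d$, Lemma~\ref{lem:baran} now gives
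\begin{equation}\label{eq:m}
m\le(1+O(\delta))\,\mu_\X(U)\,s\le(1+O(\delta))s .
\end{equation}

A point of $\X\setminus Z_t$ outside the cores lies in a margin, or in an unused grid cube contained in $U$. Such points are covered by $(2\theta/3+o(1))d^n$ cubes of side $1/d$. By Lemma~\ref{lem:thin}, the complement of the cores in $\X$ is $2\delta$-thin.

\smallskip\noindent\emph{Step 3: the change of basis is almost unitary.}
For $x=x_Q+Ru/d$ in the core of $Q$, let $\e(x)\in\C^m$ be the unit vector with entries $m_Q^{-1/2}e^{2\pi ik\cdot u}$ in the block of $Q$ and zeros elsewhere. Put $\e=0$ off the cores. Then $A(\nu)=s\int\e\e^*d\nu$.

Let $C$ be the $s\times m$ matrix with columns $\sqrt{m_Q}\,c_k(x_Q)$, $k\in\Lambda_Q$. By \eqref{eq:cube}, $|\f-C\e|\le\delta$ on the cores. Parseval's identity and $|\f|\le1$ give $\|C\|_2^2\le m$.

Define operators into $L^2(\nu)$ by $V_\nu a:=\sqrt s\,\f^\top a$ and $E_\nu b:=\sqrt s\,\e^*b$. Thus $T(\nu)=V_\nu^*V_\nu$ and $A(\nu)=E_\nu^*E_\nu$. For $\nu=\xi_d^\star$ we drop the subscript. Then $V$ is an isometry, $\|E\|_2^2\le s$, and \eqref{eq:thin} gives $\|V-EC^*\|_2^2=O(\delta)s$. So $B:=V^*E$ satisfies
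\[
\|B\|_2^2\le s,\qquad\|I-BC^*\|_1=O(\delta^{1/2})s .
\]
Together with \eqref{eq:m}, this implies
\[
\|B-C\|_2^2=\|B\|_2^2+\|C\|_2^2-2\operatorname{Re}\tr BC^*=O(\delta^{1/2})s,
\]
and therefore $\|I-CC^*\|_1=O(\delta^{1/4})s$. Hence at least $(1-O(\delta^{1/8}))s$ singular values of $C$ are within $\delta^{1/8}$ of one. In particular $m\ge(1-O(\delta^{1/8}))s$. This completes b). Letting $\delta\to0$ in \eqref{eq:m} gives $\mu_\X(U)=1$.

\smallskip\noindent\emph{Step 4: arbitrary measures.}
Let $\nu(\X)\le2$. By Steps 1 and 2, $V_\nu-E_\nu C^*$ is the sum of an operator of rank at most $2\delta s$ and one of Hilbert--Schmidt norm $O(\delta\sqrt s)$. Up to operators of rank $O(\delta^{1/8})s$, we thus have three estimates:
\begin{itemize}
\item $V_\nu-E_\nu C^*$ has operator norm at most $\delta^{1/2}$;
\item $C$ is within $\delta^{1/8}$ of a partial isometry $Y$ of rank $\min(m,s)$;
\item $E_\nu$ has operator norm at most $\delta^{-1/16}$, since $\|E_\nu\|_2^2\le2s$.
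\end{itemize}
So $V_\nu-E_\nu Y^*$ is the sum of an operator of rank $O(\delta^{1/8})s$ and one of norm $O(\delta^{1/16})$. By Weyl's inequalities, the L\'evy distance between the singular value distributions of $V_\nu$ and $E_\nu$ tends to zero with $\delta$, uniformly in $\nu$. The same holds for their squares, because both traces are at most $2s$. This is c).
\end{proof}

\section{The trigonometric problem and packings}\label{sec:trig}

\begin{defn}[Redundancy of a convex body]
For a symmetric convex body $\Omega$, let $\tau(\Omega)$ be the infimum of $\liminf\#\nu_i/|\Lambda_i|$ over all sequences $R_i\to\infty$ and probability measures $\nu_i$ on $\T^n$ with $\err A_{\Lambda_i}(\nu_i)\to0$, where $\Lambda_i:=R_i\Omega\cap\Z^n$.
\end{defn}

By a diagonal argument there is an \emph{optimal sequence}, for which $\#\nu_i/|\Lambda_i|\to\tau(\Omega)$. By interlacing and \eqref{eq:err}, the condition on $\nu_i$ is unchanged if $o(|\Lambda_i|)$ elements are added to or removed from $\Lambda_i$.

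Passing to a principal submatrix does not increase the trace norm. So $\tau(\Omega)|\Omega|$ increases with $\Omega$. Since $\tau$ is invariant under dilations, it changes by at most a factor $(1+\eps)^n$ between bodies $\Omega\subset\Omega'\subset(1+\eps)\Omega$. In particular it is continuous.

\begin{lem}\label{lem:allR}
For every $\eps>0$ and all large $R$, with $\Lambda=R\Omega\cap\Z^n$, there is a probability measure $\nu$ on $\T^n$ with $\#\nu\le(\tau(\Omega)+\eps)|\Lambda|$ and $\err A_\Lambda(\nu)\le\eps$.
\end{lem}

\begin{proof}
Take a member $\nu_i$ of an optimal sequence and put $L=\lfloor R/R_i\rfloor$. Obtain $\nu$ by dividing each atom of $\nu_i$ equally among its $L^n$ preimages under $t\mapsto Lt$. Then $A_\Lambda(\nu)$ splits over the residues $r\in\{0,\dots,L-1\}^n$. The block of $r$ is $A_{\Lambda'}(\nu_i)$ with $\Lambda'=((R\Omega-r)/L)\cap\Z^n$. For large $R$, each $\Lambda'$ differs from $\Lambda_i$ by $O(R_i^{n-1})$ elements. It suffices to take $i$ large.
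\end{proof}

Let $\Delta_{\rm lat}(\Omega)$ be the largest density of a lattice packing by $\Omega$. The Cohn--Elkies bound \cite{CE} is
\[
\Delta_{\rm CE}(\Omega):=\inf\big\{|\Omega|\varphi(0)\ :\ \varphi\text{ real Schwartz},\ \widehat\varphi\ge0,\ \widehat\varphi(0)=1,\ \varphi\le0\text{ outside }2\Omega\big\}.
\]
We use two results on tilings.
\begin{itemize}
\item If a convex body $\Omega$ satisfies $1_\Omega*\gamma'=1_{\R^n\setminus\Omega}$ almost everywhere for a positive locally finite measure $\gamma'$, then $\Omega$ tiles $\R^n$ by translations (Kolountzakis, Lev and Matolcsi \cite{KLM}, building on \cite{LM}).
\item A convex body that tiles by translations is a centrally symmetric polytope with centrally symmetric facets, and it admits a lattice tiling (Minkowski, Venkov, McMullen; see \cite{McM}). In the plane, these bodies are the parallelograms and the centrally symmetric hexagons.
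\end{itemize}

\begin{prop}[Packing bounds]\label{prop:pack}
One has $\max(1,1/\Delta_{\rm CE}(\Omega))\le\tau(\Omega)\le1/\Delta_{\rm lat}(\Omega)$. Moreover, $\tau(\Omega)=1$ if and only if $\Omega$ tiles $\R^n$ by translations.
\end{prop}

\begin{proof}
\emph{Upper bound.} Let $\Gamma$ be a packing lattice of $\Omega$. Rounding a basis of $(R+\sqrt R)\Gamma$ gives a lattice $\Gamma_R\subset\Z^n$ of index $(1+o(1))R^n\det\Gamma$. For large $R$ it has no nonzero point in $2R\Omega$. The uniform measure on $\Gamma_R^*/\Z^n$, where $\Gamma_R^*$ is the dual lattice, therefore has $A_\Lambda=I$. We call it a \emph{lattice design}. This proves the upper bound, and shows that $\tau\le1$ for tiles.

\smallskip\noindent\emph{Removing clusters.} Take an optimal sequence and drop the index. Put $A=A_\Lambda(\nu)$ and $\e(t)=|\Lambda|^{-1/2}(e^{2\pi ik\cdot t})_{k\in\Lambda}$. Let $\Pi$ be the spectral projection of $A$ on $(2,\infty)$. Then
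\[
\int|\Pi\e|^2d\nu=\tr(A\Pi)/|\Lambda|\le2\err A\to0 .
\]
Delete the atoms where $|\Pi\e|^2>1/4$. Their mass tends to zero, so the condition $\err A\to0$ is preserved.

For a remaining atom $t$, the vector $b=(I-\Pi)\e(t)$ has $b^*Ab\le2$. Also $|b^*\e(t')|\ge1/2$ when $|t'-t|\le c/R$. So this ball has mass at most $8/|\Lambda|$. After the deletion, every cube of side $1/R$ thus has mass $O(R^{-n})$, and the Plancherel--P\'olya inequality bounds the operator norm of $A$. It follows that $\|A-I\|_2^2=o(|\Lambda|)$, that is,
\begin{equation}\label{eq:HS}
\widehat\nu(0)\to1,\qquad\sum_{k\ne0}\frac{|\Lambda\cap(\Lambda+k)|}{|\Lambda|}\,|\widehat\nu(k)|^2\to0 .
\end{equation}

\smallskip\noindent\emph{A limit measure.} Let $\gamma_R:=\sum_{k\in\Z^n}|\widehat\nu(k)|^2\delta_{k/R}$. By \eqref{eq:HS}, $\gamma_R\to\delta_0$ on compact subsets of the interior of $2\Omega$. For a Schwartz function $\varphi$, Poisson summation gives
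\begin{equation}\label{eq:poisson}
\int\varphi\,d\gamma_R=R^n\iint\sum_{l\in\Z^n}\widehat\varphi\big(R(t-t'+l)\big)\,d\nu(t)\,d\nu(t').
\end{equation}
If $\widehat\varphi\ge0$, translating $\varphi$ cannot increase the modulus of this integral. Apply this to a nonnegative, positive definite bump supported inside $2\Omega$. It follows that the $\gamma_R$ give uniformly bounded mass to all unit cubes. Along a subsequence they converge, against Schwartz functions, to a positive measure $\gamma$ which equals $\delta_0$ in the interior of $2\Omega$.

Keep only the terms $t=t'$, $l=0$ in \eqref{eq:poisson}. The squared weights sum to at least $\widehat\nu(0)^2/\#\nu$, so
\begin{equation}\label{eq:pd}
\int\varphi\,d\gamma\ge\frac{\widehat\varphi(0)}{\tau(\Omega)|\Omega|}\qquad\text{whenever }\widehat\varphi\ge0 .
\end{equation}
If also $\varphi\le0$ outside $2\Omega$, the left side is at most $\varphi(0)$. This proves $\tau\ge1/\Delta_{\rm CE}$.

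\smallskip\noindent\emph{The equality case.} Write $\tilde\psi(u)=\psi(-u)$. By \eqref{eq:pd} and mollification, the symmetric form
\[
[\phi,\psi]:=\int\phi*\tilde\psi\,d\gamma-\frac{\int\phi\int\psi}{\tau(\Omega)|\Omega|}
\]
is positive semidefinite on real bounded functions of compact support. The function $1_\Omega*1_\Omega$ vanishes outside the interior of $2\Omega$, so $[1_\Omega,1_\Omega]=|\Omega|(1-1/\tau(\Omega))$. Hence $\tau\ge1$. If $\tau=1$, the Cauchy--Schwarz inequality gives $[1_\Omega,\psi]=0$ for every $\psi$. This means $1_\Omega*\gamma=1$ almost everywhere. The first tiling result, with $\gamma'=\gamma-\delta_0$, shows that $\Omega$ tiles.
\end{proof}

\section{The size of optimal designs}\label{sec:size}

\subsection{The number of support points}
\begin{thm}[Redundancy formula]\label{th:main}
For every design space $\X$,
\[
\lambda^\star(\X)=\int\tau(\Omega_x)\,d\mu_\X(x).
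\]
Moreover:

a) If finitely supported positive measures $\nu_d$ on $\X$, given for infinitely many $d$, satisfy $\nu_d(\X)\le1+o(1)$ and $\err T(\nu_d)\to0$, then $\liminf\#\nu_d/s(d)\ge\lambda^\star(\X)$. In particular, every $D$-optimal design has at least $(\lambda^\star(\X)-o(1))s(d)$ support points.

b) $\lambda^\star(\X)=1$ if and only if $\Omega_x$ tiles $\R^n$ by translations for almost every $x\in U$.
\end{thm}

\begin{proof}
Denote the integral by $\mathcal I$.

\emph{Lower bound.} Let $\nu_d$ be as in a), and pass to a subsequence realizing the lower limit. Apply Theorem~\ref{th:red} with $\eps\to0$ and $R\to\infty$, both slowly enough in terms of $d$. By \eqref{eq:err},
\[
\sum_Qm_Q\err A_{\Lambda_Q}(\nu_{d,Q})=o(s).
\]
Let $Q(x)$ be the cube containing $x$. It exists for $x\in U$ outside a set whose volume tends to zero. Since $m_Q\ge cR^n$, the error of the block $Q(x)$ tends to zero in measure. The body attached to $Q(x)$ tends to $\Omega_x$ in measure. Along a further subsequence both converge almost everywhere.

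At such a point $x$, the mass of $\nu_{d,Q(x)}$ tends to one, and $\Lambda_{Q(x)}$ differs from $R\Omega_x\cap\Z^n$ by $o(R^n)$ elements. Hence $\liminf\#\nu_{d,Q(x)}/R^n\ge\tau(\Omega_x)|\Omega_x|$. Finally,
\[
\#\nu_d\ge\sum_Q\#\nu_{d,Q}=d^n\int\frac{\#\nu_{d,Q(x)}}{R^n}\,dx .
\]
Fatou's lemma and $s\sim d^n/n!$ give $\liminf\#\nu_d/s\ge\mathcal I$. In particular $\lambda^\star\ge\mathcal I$.

\emph{Upper bound.} Fix $\eps$, and take a block model with $R$ so large that Lemma~\ref{lem:allR} applies to every $\Omega_j$. Translating a measure on $\T^n$ does not change the eigenvalues of its information matrix. So we may assume that the measures of that lemma have mass at most $2n\eta$ outside $[\eta,1-\eta]^n$. Delete that mass, and copy the rest into each core of the corresponding type, multiplied by $m_Q/s$.

The resulting measure $\nu$ has mass at most $1+\eps$ and at most $(\mathcal I+O(\eps))s$ atoms, and $\err A(\nu)=O(\eps)$. By Theorem~\ref{th:red}, all but $k=o_\eps(1)s$ eigenvalues of $T(\nu)$ are at least $1-o_\eps(1)$. Add the $k$ points of Lemma~\ref{lem:pad}a), each with weight $1/s$, and normalize. This design has efficiency $1-o_\eps(1)$. Letting $\eps\to0$ slowly gives $\lambda^\star\le\mathcal I$.

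Part b) follows from Proposition~\ref{prop:pack}, since $\mu_\X$ is a probability measure with positive density on $U$.
\end{proof}

\subsection{Restoring the integrality constraints}
\begin{thm}[Exact designs]\label{th:exact}
Let $N_d\ge s(d)$ and $N_d/s(d)\to\lambda<\infty$.

a) The best efficiency of an exact design with $N_d$ runs converges to a number $E_\X(\lambda)>0$ that depends only on $\X$ and $\lambda$.b) If $\lambda<\lambda^\star(\X)$, then $E_\X(\lambda)<1$.

c) If $\lambda\ge1/\Delta_{\rm lat}(\Omega_x)$ for almost every $x$, then $E_\X(\lambda)=1$.

\noindent In particular, $E_\X(1)=1$ if and only if $\lambda^\star(\X)=1$.
\end{thm}

\begin{proof}
a) For $0\le\kappa<1/4$, let $L_\kappa(d)$ be the maximum of $s^{-1}\log\det(\kappa I+S)$ over sums $S$ of at most $N_d$ matrices $\f(x)\f(x)^\top$. Then $L_\kappa\ge L_0=s^{-1}\log D(N_d)\ge-1$.

Let $S$ be a maximizer for $\kappa>0$, with $k$ eigenvalues below $\sqrt\kappa$. Since $\log(\kappa+a)\le a$, we have $-s\le k\log(2\sqrt\kappa)+N_d$. So $k=o_\kappa(1)s$. The product of the other eigenvalues is at least $(1+\sqrt\kappa)^{-s}\det(\kappa I+S)$. Adding $k$ runs and then removing $k$ runs, by Lemma~\ref{lem:pad}, gives $L_0\ge L_\kappa-o_\kappa(1)$. It is therefore enough to show that $L_\kappa(d)$ converges for fixed $\kappa>0$.

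Fix $\eps$ and $R$ in Theorem~\ref{th:red}. The eigenvalue distributions involved have bounded means, and $\log(\kappa+a)$ grows sublinearly. So $L_\kappa(d)=L'(d)+o_\eps(1)$, where
\[
L'(d):=\frac1s\max\sum_Q\log\det\Big(\kappa I+\frac1{m_Q}A_{\Lambda_Q}\Big(\sum_i\delta_{t_{Q,i}}\Big)\Big).
\]
The maximum is over at most $N_d$ points $t_{Q,i}\in[\eta,1-\eta]^n$ in all.

Each summand depends only on the type of $Q$ and on its points. The number of cubes of each type, divided by $s$, has a positive limit. Given $\beta>0$, take $d$ large and $d'$ much larger. Then $\lfloor(1-\beta)s(d')/s(d)\rfloor$ copies of a maximizer for $d$ fit into the model for $d'$, and they leave a fraction $O(\beta)$ of the blocks unused. Thus $L'(d')\ge L'(d)-C_\kappa\beta$. Hence $L'$ converges. As $\eps$ is arbitrary, $L_\kappa$ converges too. By Lemma~\ref{lem:pad}b), the limit of $L_0$ depends on $(N_d)$ only through $\lambda$.

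b) This follows from a) and the definition of $\lambda^\star$.

c) Each $\Omega_j$ has a packing lattice of determinant at most $(1+\eps)^n\lambda|\Omega_j|$. Dilate it to get equality. Repeat the upper bound construction of Theorem~\ref{th:main} with the corresponding lattice designs. It produces at most $(\lambda+O(\eps))s$ points, each of weight $(1+O(\eps))/(\lambda s)$. So all but $o_\eps(1)s$ eigenvalues of $\sum\f(x_i)\f(x_i)^\top$ are at least $\lambda-o_\eps(1)$. The two parts of Lemma~\ref{lem:pad} give $D(N_d)^{1/s}\ge\lambda-o_\eps(1)$.

The last statement follows because convex tiles have $\Delta_{\rm lat}=1$.
\end{proof}

\begin{rem}[Fekete points and Fej\'er's problem]\label{rem:fejer}
The best exact designs with $s$ runs are supported on Fekete points, so $E_\X(1)$ is their limiting efficiency. Fej\'er's problem \cite{Fejer,Bos} asks for $s$ interpolation nodes in $\X$ whose Lagrange polynomials satisfy $\sum l_i^2\le1$ on $\X$. If $\xi$ is uniform on the nodes, then $\sum l_i^2=\f^\top T(\xi)^{-1}\f$. Its integral against $\xi_d^\star$ is $s^{-1}\tr T(\xi)^{-1}\ge1/\eff_d(\xi)$. Hence $\max_\X\sum l_i^2\ge1/E_\X(1)-o(1)$ for all choices of nodes. If $\lambda^\star(\X)>1$, the problem has no solution in high degree, even approximately.
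\end{rem}

\subsection{Cubature formulas}
\begin{cor}\label{cor:cub}
Let $\sigma$ be a finite measure on $\X$ with a density that is positive almost everywhere. Let $\nu_d$ be a positive cubature formula for $\sigma$, exact on $\R[x]_{2d}$, with nodes anywhere in $\R^n$. Then $\#\nu_d\ge(\lambda^\star(\X)-o(1))s(d)$.
\end{cor}

\begin{proof}
First, $\err T(\mu_\X)\to0$. Indeed, in a block model with $R$ large, spread the mass $m_Q/s$ uniformly on each $Q$. This measure $\nu$ is within $O(\eps)$ of $\mu_\X$ in total variation, and $\err A(\nu)\le2n\eta$. Now use Theorem~\ref{th:red}, \eqref{eq:err} and $\|T(\nu)-T(\nu')\|_1\le s\|\nu-\nu'\|_{\rm TV}$.

Polynomials are dense in $L^2(\sigma)$, so there is a polynomial $p$ with $\|p^2\sigma-\mu_\X\|_{\rm TV}\le\eps$. There is also a polynomial $q$ with $q\ge1$ on $\R^n\setminus\X$ and $\int q^2p^2d\sigma\le\eps$. To get it, take $\X$ inside the ball of radius $\rho/2$, approximate a suitable continuous function on the ball of radius $2\rho$, and add a high power of $|x|^2/\rho^2$.

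Let $\nu'_d$ be the restriction of $p^2\nu_d$ to $\X$. In degree $d-\deg p-\deg q$, exactness gives
\[
T(p^2\sigma)-T(q^2p^2\sigma)\preccurlyeq T(\nu_d')\preccurlyeq T(p^2\sigma).
\]
So $\err T(\nu'_d)\le2\eps+o(1)$, and $\nu'_d$ has mass at most $1+\eps$. Let $\eps\to0$ slowly and apply Theorem~\ref{th:main}a).
\end{proof}

A Gaussian formula is exact on $\R[x]_{2d}$ with $s(d)$ nodes; its weights are then positive. When $\lambda^\star(\X)>1$, the corollary excludes such formulas in high degree. It also excludes positive formulas attaining M\"oller's bound \cite{Moller}, which is $s(d)+O(d^{n-1})$.

\section{Convex design spaces}\label{sec:convex}

\subsection{Strips and inscribed ellipses}
In this subsection $\X$ is any convex body. Put $G_x:=2\pi\Omega_x$ and $H_x:=2\pi h_x$. If $\X-x\subset\rho(\X'-x')$, the definition gives $G^{\X'}_{x'}\subset\rho\,G^\X_x$. Hence $G_x$ is continuous in $(\X,x)$.

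For a unit vector $u$, let $\ell_u$ be the affine function with gradient in the direction $u$ that maps $\X$ onto $[-1,1]$. We call $\{|\ell_u|\le1\}$ the \emph{strip} of $u$ and $\{\ell_u=0\}$ its \emph{median}. With $a$ the support function of $\X-x$, put
\[
\omega_u(x):=\frac{\nabla\ell_u}{\sqrt{1-\ell_u(x)^2}}=\frac{u}{\sqrt{a(u)a(-u)}}\in G_x .
\]
The next lemma is a form of the inscribed ellipse method of Sarantopoulos \cite{Sar}, which was identified with Baran's method in \cite{BLMR}. It is proved in the appendix.

\begin{lem}\label{lem:ellipse}
Let $x\in U$ and $y\ne0$.

a) $H_x(y)^2$ is the maximum of $\mathbb E(Z\cdot y)^2$ over centered random vectors $Z$ in the polar body $(\X-x)^\circ$.

b) For some $c$, the ellipse $c+(x-c)\cos\theta+y\sin\theta/H_x(y)$ lies in $\X$.

c) If $\X$ is centrally symmetric, then $G_x=\conv\{\omega_u(x):|u|=1\}$. For a centrally symmetric polytope, the facet normals $u$ suffice.
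\end{lem}

If $\X$ is a simplex, so is $(\X-x)^\circ$. By Jensen's inequality, the maximum in a) is then attained by the unique centered law on its vertices. So $G_x$ is an ellipsoid.

\begin{lem}\label{lem:vertex}
Let $\mathcal U$ be the countable set of unit normals to the facets of $\X-\X$. If $G_x$ is a polytope, each of its vertices is $\omega_u(x)$ for some $u\in\mathcal U$.
\end{lem}

\begin{proof}
Let $\omega$ be a vertex, $u=\omega/|\omega|$, and $y$ an interior point of its normal cone. Let $Z$ be optimal for $y$ in Lemma~\ref{lem:ellipse}a). The quadratic form $y'\mapsto(\omega\cdot y')^2-\mathbb E(Z\cdot y')^2$ vanishes at $y$ and is nonnegative near $y$. So it is positive semidefinite, and $Z$ lies on the line $\R u$. A centered variable in $[-1/a(-u),1/a(u)]$ has variance at most $1/(a(u)a(-u))$. Thus $|\omega|\le|\omega_u(x)|$, which forces $\omega=\omega_u(x)$.

Put $\rho=\sqrt{a(-u)/a(u)}$. Every $y$ in the facet of $G_x^\circ$ dual to $\omega$ satisfies
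\[
v\cdot y\le\sqrt{a(v)a(-v)}\le\tfrac12\big(\rho\,a(v)+\rho^{-1}a(-v)\big)\qquad(|v|=1),
\]
with equality throughout at $v=u$. So $\rho\X-\rho^{-1}\X$ has a facet with normal $u$. The dimension of that face does not depend on $\rho>0$, whence $u\in\mathcal U$.
\end{proof}

\subsection{The classification}
\begin{thm}[Convex design spaces]\label{th:convex}
For a convex design space $\X$, the following statements are equivalent:
\begin{itemize}
\item $\lambda^\star(\X)=1$;
\item the efficiency of the Fekete points of $\X$ tends to one;
\item $\X$ is an interval, a parallelogram or a centrally symmetric hexagon.
\end{itemize}
Furthermore, for every $n\ge3$ there is $c_n>0$ such that $\lambda^\star(\X)\ge1+c_n$ for all convex design spaces in $\R^n$.
\end{thm}

\begin{proof}
The first two statements are equivalent by Theorem~\ref{th:exact}. For the three listed shapes, Lemma~\ref{lem:ellipse}c) shows that $G_x$ is an interval or a symmetric polygon with at most six vertices. So it tiles, and $\lambda^\star=1$. We turn to the converse.

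\smallskip\noindent\emph{Dimension $n\ge3$.} Let $\X$ be any convex body, and suppose that $G_x$ tiles. Its facets are centrally symmetric, so they are not simplices. By Lemma~\ref{lem:vertex}, there are pairwise nonparallel $u_0,\dots,u_n\in\mathcal U$ and a vector $y$ with $\omega_{u_i}(x)\cdot y=1$ for all $i$. Fix a nontrivial relation $\sum\alpha_i\nabla\ell_{u_i}=0$ for this tuple. Then
\begin{equation}\label{eq:rel}
\sum_i\alpha_i\sqrt{1-\ell_{u_i}(x)^2}=0 .
\end{equation}
The left side is real analytic on $U$. It is not identically zero, because on a generic line the square roots have distinct branch points. There are countably many tuples, so $G_x$ tiles only for $x$ in a null set.

Consequently $\int(\tau(\Omega_x)-1)\,d\mu_\X>0$ for every convex body. By continuity and Fatou's lemma, this integral is lower semicontinuous in $\X$. So it has a positive minimum $c_n$ on the compact family of convex bodies lying between the balls of radii $1$ and $n$ centered at $0$. For a design space it equals $\lambda^\star-1$. Since $\lambda^\star$ is affinely invariant, John's theorem gives the last statement of the theorem.

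\smallskip\noindent\emph{Dimension $n=2$.} Suppose that $\lambda^\star(\X)=1$. Then $G_x$ has at most six vertices for almost every $x$, hence for every $x\in U$ by continuity. The set $\mathcal U$ is finite because $\X-\X$ is semi-algebraic. We need two observations.

(i) \emph{If several points $\omega_u(x)$ lie on one edge of $G_x$, their medians are concurrent.} Let $y$ be an outer normal to the edge, and take the ellipse of Lemma~\ref{lem:ellipse}b). On it, $\ell_u=\ell_u(c)+\alpha\cos\theta+\beta\sin\theta$, where $\ell_u(c)+\alpha=\ell_u(x)$ and $\beta=\sqrt{1-\ell_u(x)^2}>0$. Since $|\ell_u|\le1$ on $\X$,
\[
|\ell_u(c)|+\sqrt{\alpha^2+\beta^2}\le1=\sqrt{(\ell_u(c)+\alpha)^2+\beta^2}.
\]
This is equality in the triangle inequality, and it forces $\ell_u(c)=0$.

(ii) \emph{If $\mathcal V\subset\mathcal U$ and $G_x=\conv\{\omega_u(x):u\in\mathcal V\}$ for all $x$, then $\X$ is the intersection of the strips of $\mathcal V$.} Indeed, let $z\in\partial\X$ have outer normal $v$. Then $|\omega_v(x)|\to\infty$ as $x\to z$, so $|\ell_u(z)|=1$ for some $u\in\mathcal V$.

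Call $x$ \emph{concurrent} if the medians of all $u\in\mathcal U$ with $\omega_u(x)\in\partial G_x$ pass through one point $c(x)$. Near a given $x$, this set of directions can only shrink. So the concurrent points form an open set, on which $c(x)$ is locally constant. By (i), $x$ is not concurrent exactly when $G_x$ is a hexagon whose vertices have three nonconcurrent medians. These six vertices persist near $x$, and there can be no others. So the nonconcurrent points also form an open set, on which the three medians are locally constant. As $U$ is connected, one of the two sets is empty.

If all points are concurrent, (ii) shows that $\X$ is an intersection of strips symmetric about one point $c$. Lemma~\ref{lem:ellipse}c) gives $G_c=(\X-c)^\circ$. So $\X$ is a parallelogram or a centrally symmetric hexagon.

Suppose that no point is concurrent. Then $\X$ is the intersection of three strips $\{|\ell_i|\le1\}$. Write $\sum\alpha_i\nabla\ell_i=0$ with all $\alpha_i\ne0$, and put $b_i=|\alpha_i|\sqrt{1-\ell_i^2}$. The corresponding vertices satisfy $\sum\pm b_i\omega_i=0$. None of them lies in the symmetric convex hull of the other two, so $|b_2-b_3|\le b_1$ on $\X$.

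Number the strips so that $\X$ has a side in $\{|\ell_1|=1\}$. On the line of any such side, the quadratics $b_2^2$ and $b_3^2$ agree, so they have the same roots. That side is therefore a diagonal of the parallelogram $\{|\ell_2|\le1,\ |\ell_3|\le1\}$. The two diagonals are not parallel, so there is just one such side, and $\X$ is a triangle. But then $G_x$ is an ellipse, a contradiction.
\end{proof}

\section{Examples}

\subsection{Polygons}
Fekete points are asymptotically $D$-optimal on the regular hexagon. They are not on the triangle, on the regular octagon, or on Wynn's polygon, the kite studied in \cite{DGHHL}. On these three sets, Remark~\ref{rem:fejer} and Corollary~\ref{cor:cub} apply with $\lambda^\star>1$.

\subsection{Balls and simplices}
For the unit ball, Lemma~\ref{lem:ellipse}c) gives $G_x=\{\omega:|\omega|^2-(\omega\cdot x)^2\le1\}$. So $G_x$ is an ellipsoid, as it is for a simplex. Both packing constants are linearly invariant. Writing $B^n$ for the Euclidean ball, we obtain for balls and simplices
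\[
1/\Delta_{\rm CE}(B^n)\le\lambda^\star(\X)\le1/\Delta_{\rm lat}(B^n).
\]
The two densities both equal $\pi^4/384$ for $n=8$ \cite{Via} and $\pi^{12}/12!$ for $n=24$ \cite{CKMRV}. Hence
\[
\lambda^\star=\frac{384}{\pi^4}\approx3.94\quad(n=8),\qquad\lambda^\star=\frac{12!}{\pi^{12}}\approx518.2\quad(n=24).
\]
By Theorem~\ref{th:exact}, in these dimensions exact designs with $N\sim\lambda s$ runs can reach efficiency one if and only if $\lambda\ge\lambda^\star$.

For the disc and the triangle, the planar bound of \cite{CE} gives $1.102<\lambda^\star\le2\sqrt3/\pi<1.103$. For large $n$, Cohn and Zhao \cite{CZ} show that the Cohn--Elkies bound is at most $2^{-0.599n}$. Thus $2^{0.599n}\le\lambda^\star\le2^n$, and an exponential factor in \eqref{eq:range} is necessary.

\subsection{Cubes}
For $[-1,1]^n$, the body $G_x$ is a linear image of the cross-polytope. The octahedron has lattice packing density $18/19$, so $1<\lambda^\star\le19/18$ for $n=3$. The inscribed ball of the regular cross-polytope occupies a fraction $(\pi/2e)^{n/2+o(n)}$ of its volume. Monotonicity of $\tau(\Omega)|\Omega|$ and the bound for ellipsoids give $\lambda^\star\ge1.15^n$ for large $n$.

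\subsection{A non-convex design space}
The image of $[-1,1]^n$ under the elementary symmetric polynomials carries a positive weight with Gaussian cubature formulas of all degrees \cite{BSX}. By Corollary~\ref{cor:cub}, it has $\lambda^\star=1$. So convexity cannot be dropped from Theorem~\ref{th:convex}.

\section{Conclusion}
In high degree, the number of points needed for efficient polynomial regression is governed by a packing problem for the Bernstein bodies of the design space. One point per parameter suffices exactly when they tile, and in the convex case this leaves three shapes.

Our results are asymptotic, and they give no explicit degree from which the bounds apply. For designs that are exactly optimal, $\lambda^\star(\X)$ is only a lower bound on the number of points per parameter. In particular, we do not decide Fej\'er's problem on parallelograms and centrally symmetric hexagons.

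\appendix
\section{Proofs of Lemmas~\ref{lem:baran} and~\ref{lem:ellipse}}

\begin{proof}[Proof of Lemma~\ref{lem:baran}]
By monotone convergence, we may replace $\Omega_x$ by the symmetric convex hull $\Omega'_x$ generated by finitely many pairs $(p_j,k_j)$. Let $h'_x$ be its support function. The function
\[
w(z):=\max_jk_j^{-1}|\operatorname{Im}\arccos p_j(z)|
\]
is continuous and plurisubharmonic on $\C^n$, and $w\le\log^+|z|+C$. We use three standard facts on the Monge--Amp\`ere operator, with $dd^c=2i\partial\bar\partial$ \cite{Klimek,BT}:
\begin{itemize}
\item for such a function $w$, the measure $\mu:=(dd^cw)^n$ has mass at most $(2\pi)^n$;
\item the operator is weakly continuous under locally uniform convergence;
\item if $h$ is the support function of a compact convex set $K$, then $(dd^ch(\operatorname{Im}z))^n$ is $n!\,|K|$ times Lebesgue measure on $\R^n$.
\end{itemize}
For $x\in U$, the functions $w(x+tz)/t$ converge locally uniformly to $2\pi h'_x(\operatorname{Im}z)$ as $t\downarrow0$. With $\mathcal B$ the open unit ball of $\C^n$, we get
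\[
\liminf_{t\downarrow0}t^{-n}\mu(x+t\mathcal B)\ge(2\pi)^nn!\,|\Omega_x'|\,|\mathcal B\cap\R^n| .
\]
Fubini's theorem gives $\int_Ut^{-n}\mu(x+t\mathcal B)\,dx\le(2\pi)^n|\mathcal B\cap\R^n|$. Fatou's lemma concludes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ellipse}]
Suppose that $\X$ contains an ellipse $x+b(\cos\theta-1)+y\sin\theta/\sqrt\beta$. The Bernstein--Szeg\H o inequality for trigonometric polynomials then gives $H_x(y)\le\sqrt\beta$.

If $\X=-\X$, take $b=x$. This ellipse lies in the strip of $u$ exactly when $|\omega_u(x)\cdot y|\le\sqrt\beta$. This proves c).

In general, let $\beta$ be the maximum in a). It is the value at $0$ of the concave envelope of $u\mapsto(u\cdot y)^2$ on $(\X-x)^\circ$. A supergradient at $0$ provides $b$ with $(u\cdot y)^2/\beta\le1+2u\cdot b$ on $(\X-x)^\circ$. Hence
\[
-u\cdot b+\sqrt{(u\cdot b)^2+(u\cdot y)^2/\beta}\le1\qquad(u\in(\X-x)^\circ),
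\]
which says that the ellipse lies in $\X$. For a) and b), it remains to prove $H_x(y)\ge\sqrt\beta$.

By Carath\'eodory's theorem, an optimal law has finitely many atoms $u_1,\dots,u_r$, with weights $w_j>0$. The affine functions $\lambda_j(z)=w_j(1-u_j\cdot(z-x))$ map $\X$ into the standard simplex, and they map $x$ to its interior point $w$. For a generic unit vector $v\in\R^r$ and $\sigma\in\{\pm1\}^r$, the functions
\[
\theta_\sigma(\lambda):=2\arccos\sum_j\sigma_jv_j\sqrt{\lambda_j}
\]
are smooth near $w$. The average $2^{-r}\sum_\sigma\cos(d\theta_\sigma)$ is a polynomial of degree at most $d$ in $\lambda$, bounded by one on the simplex. Choose $d\to\infty$ so that all $d\theta_\sigma(w)$ tend to zero modulo $2\pi$. The local limit at $w$ is then $2^{-r}\sum_\sigma\cos(\nabla\theta_\sigma(w)\cdot u)$.

Apply Lemma~\ref{lem:local} to the simplex, with $g=\prod\lambda_j$. It shows that each $\nabla\theta_\sigma(w)$ belongs to the body $G_w$ of the simplex. Composing polynomials with $\lambda$ gives $\nabla(\theta_\sigma\circ\lambda)(x)\in G_x$.

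Take $\sigma=(1,\dots,1)$, and let $v$ tend to the unit vector with entries $\sqrt{w_j/\beta}\,(u_j\cdot y)$. In the limit $\sum v_j\sqrt{w_j}=0$, and $\partial_y(\theta_\sigma\circ\lambda)(x)=\sum_jv_j\sqrt{w_j}\,(u_j\cdot y)=\sqrt\beta$.
\end{proof}

\end{document}
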